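# The contact sphere theorem without pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed contact 3-manifold with a compatible metric of nonnegative sectional curvature is universally tight. Unless the metric is flat, the universal cover is the standard contact 3-sphere. This removes the pinching hypothesis from the contact sphere theorem of Etnyre–Komendarczyk–Massot and Ge–Huang. The curvature bound is sharp. The same conclusion holds for pointwise 1/4-pinched Ricci curvature. The proof uses spectral flow and an anisotropic deformation of the Seiberg–Witten equations.

## 1. Introduction

Let $(M,\xi)$ be a closed connected contact 3-manifold. A metric $g$ is *compatible* with $\xi$ if $\xi=\ker\alpha$ with
$$|\alpha|=1,\qquad *d\alpha=\theta\alpha$$
for a constant $\theta>0$ [CH, EKM]. Equivalently, $\xi$ is orthogonal to a unit vector field $R$ with $\operatorname{curl}R=\theta R$. This field is the Reeb field of $\alpha$. We rescale so that $\theta=2$.

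Every cooriented contact structure has compatible metrics, and a basic question is whether their curvature detects tightness.

* Etnyre, Komendarczyk and Massot [EKM] proved the *contact sphere theorem*: if the sectional curvature is positive and strictly $4/9$-pinched, then the universal cover is $(S^3,\xi_{\rm std})$.
* Ge and Huang [GH] improved $4/9$ to $1/4$ and left open whether $1/4$ is optimal. To my knowledge this is the best previous result.
* Hozoori [Ho] conjectured that positive Ricci curvature suffices.
* Peralta-Salas and Slobodeanu [PS] showed that the condition $|\alpha|=1$ cannot be dropped: the round sphere carries overtwisted nonvanishing curl eigenfields.

We show that no pinching is needed.

**Theorem A.** *If $(M,\xi)$ has a compatible metric with $\sec\ge0$, then $\xi$ is universally tight. Either the metric is flat and the universal cover is $(\mathbb R^3,\xi_{\rm std})$, or the universal cover is $(S^3,\xi_{\rm std})$.*

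Theorem A follows from a statement about Ricci curvature. Put
$$w=\tfrac12\operatorname{Ric}(R,R),\qquad \kappa=\tfrac12\operatorname{tr}_\xi\operatorname{Ric},\qquad Y=\text{the $\xi$-component of }\operatorname{Ric}(R),$$
and consider the pointwise condition
$$w>0,\qquad |Y|^2<2w\kappa,\qquad |Y|^2\le 2w\operatorname{Ric}(v,v)\ \text{ for all unit }v\in\xi. \tag{H}$$

**Theorem B.** *If a compatible metric satisfies (H) everywhere, then the universal cover of $(M,\xi)$ is $(S^3,\xi_{\rm std})$.*

Condition (H) holds if $\operatorname{Ric}>0$ and $R$ is an eigenvector of $\operatorname{Ric}$. It also holds if the extreme Ricci eigenvalues satisfy $0<\lambda_+<4\lambda_-$ at each point. Indeed, evaluating $(\operatorname{Ric}-\lambda_-)(\lambda_+-\operatorname{Ric})\ge0$ on $R$ gives
$$|Y|^2\le(2w-\lambda_-)(\lambda_+-2w)\le 2w\big(\sqrt{\lambda_+}-\sqrt{\lambda_-}\big)^2<2w\lambda_- .$$
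So Theorem B proves Hozoori's conjecture in these cases. We do not prove it for all metrics with $\operatorname{Ric}>0$.

The lower bound in Theorem A cannot be relaxed, even at bounded diameter.

**Proposition C.** *There is $D>0$ such that, for every $\epsilon>0$, some overtwisted contact structure on $S^3$ has a compatible metric with $\theta=2$, diameter at most $D$, and $\sec\ge-\epsilon$.*

**Method.** The proofs in [EKM, GH] cover the manifold by two balls, using an injectivity radius estimate that comes from pinching. We proceed differently. First, a spectral flow argument shows that $\xi$ is homotopic to $\xi_{\rm std}$ as a plane field (§3). Next, assuming that $\xi$ is overtwisted, we glue a 4-ball to a symplectic cap of $\xi$ so that the resulting closed manifold has vanishing Seiberg–Witten invariants (§4). Finally, we show that one of these invariants is odd (§§5–6).

The last step starts from Taubes's canonical solution [Ta], which Kronheimer and Mrowka used on symplectizations [KM1]. Taubes's uniqueness argument needs the symplectic form to be large, whereas ours tends to zero towards the ball. The main new ingredient is Proposition 5.1. It gives uniqueness at all scales, once the curvature equation is deformed by a tensor built from $\nabla R$.

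**Results used.** Besides standard elliptic theory and the construction of the Seiberg–Witten invariants [Mo], we use the following.

* **(F1)** On a closed simply connected 3-manifold with $\operatorname{Ric}\ge0$, normalized Ricci flow converges to a round metric. It preserves positive scalar curvature (psc) [H1, H2].
* **(F2)** A metric on $S^3$ joined to a round metric through psc metrics extends to a psc metric on $B^4$ that is a product near the boundary [GL].
* **(F3)** Every tight contact structure on $S^3$ is standard [El].
* **(F4)** Every closed connected contact 3-manifold is obtained from any overtwisted one by Legendrian surgery on a link [EH, DGS]. The trace of the surgery is a symplectic cobordism [We].
* **(F5)** The Seiberg–Witten invariants of $X_1\#X_2$ vanish if $b^+(X_1)>0$ and $b^+(X_2)>0$ [Wi, Ni].

## 2. Curvature and the Reeb field

Define an endomorphism $P$ of $TM$ by
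$$Pv=-\tfrac12R\times\nabla_vR,\qquad\text{so that}\qquad \nabla_vR=2R\times Pv .$$
Let $|P|$ be its Hilbert–Schmidt norm, and let $\operatorname{div}P=\sum_j(\nabla_{e_j}P)e_j$.

**Lemma 2.1.** *The tensor $P$ is symmetric, $PR=0$, $\operatorname{tr}P=1$, and*
$$|P|^2=1-\tfrac w2,\qquad \det(P|_\xi)=\tfrac w4,\qquad \operatorname{div}P=-\tfrac12R\times Y .$$
*In particular, where $w>0$ the eigenvalues of $P$ lie in $[0,1)$.*

*Proof.* We have $\nabla_RR=(\operatorname{curl}R)\times R=0$, so $PR=0$. The image of $P$ lies in $\xi$. In an oriented orthonormal frame $(e_1,e_2,R)$, the equations $\operatorname{div}R=0$ and $\langle\operatorname{curl}R,R\rangle=2$ read $P_{12}=P_{21}$ and $P_{11}+P_{22}=1$.

Bochner's formula gives $\operatorname{tr}\nabla^2R=\operatorname{Ric}(R)-4R$. Its inner product with $R$ gives $-4|P|^2=2w-4$, and hence the determinant. Its cross product with $R$ gives $\operatorname{div}P$. ∎

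Where $w<1$, put $\tau=\sqrt{1-w}$ and choose a local oriented orthonormal eigenframe $(e_1,e_2,e_3=R)$ of $P$, with
$$\nabla_{e_1}R=(1+\tau)e_2,\qquad \nabla_{e_2}R=-(1-\tau)e_1 .$$
Let $\varpi(v)=\langle\nabla_ve_1,e_2\rangle$, $\varpi_j=\varpi(e_j)$, and $U=\varpi_2e_1-\varpi_1e_2$. Let $K$ be the sectional curvature of $\xi$.

The structure equations give $d\varpi(e_1,e_2)=-K-w$ and $[e_1,e_2]=-\varpi_1e_1-\varpi_2e_2-2R$. Hence
$$K=-\operatorname{div}U-2\varpi_3-w. \tag{2.1}$$
Differentiating $P$ gives $2\operatorname{div}P=(e_1\tau+2\tau\varpi_2)e_1-(e_2\tau-2\tau\varpi_1)e_2$. Writing $\nabla^\xi$ for the $\xi$-component of the gradient, we get
$$|Y|=|\nabla^\xi\tau+2\tau U|. \tag{2.2}$$
By the Riccati equation for the geodesic field $R$, the Jacobi operator $v\mapsto \operatorname{Rm}(v,R)R$ on $\xi$ has matrix
$$\begin{pmatrix}w+2\tau\varpi_3&-R\tau\\-R\tau&w-2\tau\varpi_3\end{pmatrix}. \tag{2.3}$$
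We also use $\mathcal E=\frac12\operatorname{scal}g-\operatorname{Ric}$. For a unit vector $n$, the number $\mathcal E(n,n)$ is the sectional curvature of $n^\perp$.

**Proposition 2.2.** *If $\sec\ge0$, then either (H) holds everywhere, or $g$ is flat and the universal cover is $(\mathbb R^3,\xi_{\rm std})$.*

*Proof.* We have $\mathcal E\ge0$, $\mathcal E(R,R)=K$, and $\mathcal E(v,v)\le2w$ for unit $v\in\xi$. The Cauchy–Schwarz inequality for $\mathcal E$ gives
$$|Y|^2\le2wK. \tag{2.4}$$
Also $\operatorname{Ric}(v,v)\ge K$ and $\kappa=K+w$. So (H) holds wherever $w>0$.

We claim that the zero set of $w$ is open. Let $w(p)=0$, and work in a ball around $p$ on which $\tau\ge\frac12$. Since (2.3) is nonnegative, $|Rw|\le2w$ and $|\varpi_3|\le w$. Put $w_\epsilon=w+\epsilon$. Equations (2.1), (2.2), (2.4) and $\nabla w=-2\tau\nabla\tau$ give
$$\operatorname{div}\Big(\!-\frac U{w_\epsilon}\Big)\ge-1+\frac{\frac12|\nabla^\xi\tau+2\tau U|^2-2\tau\langle U,\nabla\tau\rangle}{w_\epsilon^2}
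=-1+\frac{\frac12|\nabla^\xi\tau|^2+2\tau^2|U|^2}{w_\epsilon^2}.$$
Multiply by the square of a cutoff function, integrate by parts, and absorb the term linear in $U/w_\epsilon$. Together with $|Rw|\le 2w$, this bounds $\nabla\log w_\epsilon$ in $L^2$ on a smaller ball, uniformly in $\epsilon$.

Suppose $w$ is not identically zero on that ball. Then the Poincaré inequality gives $\log w\in H^1$. Since $|Rw|\le 2w$, the smooth nonnegative function $w$ vanishes on the Reeb segment through $p$. Therefore $w\le C\varrho^2$, where $\varrho$ is the distance to the segment. By Fubini's theorem there is a transverse disc on which $\log w\in H^1$ and $\log w\le2\log\varrho+C$. This is impossible, because the circular means of an $H^1$ function on a disc are $O(|\log\varrho|^{1/2})$. The claim follows.

Thus either $w>0$ everywhere or $w\equiv0$. In the second case (2.1)–(2.4) give $\varpi=0$ and $K=0$. So $g$ is flat and $e_1$ is parallel. On the universal cover take $e_1=\partial_z$. Then $\alpha=\cos2z\,dx-\sin2z\,dy$ in suitable Euclidean coordinates, and this defines the standard structure. ∎

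Hence Theorem B implies Theorem A.

Now assume (H). Then $\operatorname{Ric}\ge0$ and $\operatorname{scal}=2(w+\kappa)>0$. If $\pi_1(M)$ were infinite, the universal cover would split isometrically as $S^2\times\mathbb R$ [CG]. Since $\operatorname{Ric}(R,R)>0$, the field $R$ would project to a nowhere zero vector field on $S^2\times\{0\}$, which is impossible. So the universal cover is compact, and it is $S^3$ by (F1).

**In §§3–6 we assume that $M\cong S^3$ and that (H) holds.** By (F3), it remains to prove that $\xi$ is tight.

## 3. The homotopy class of $\xi$

Let $\mathbb H=\mathbb R\oplus TM$ be the bundle of quaternion algebras with $uv=-\langle u,v\rangle+u\times v$ for $u,v\in TM$. For $A\in\Gamma(\operatorname{End}TM)$ define
$$\nabla^A_v\Phi=\nabla_v\Phi+\Phi\,A(v),\qquad \mathcal D_A=\sum_je_j\nabla^A_{e_j}.$$
The connection $\nabla^A$ is metric and compatible with left multiplication by $TM$. So $\mathcal D_A$ is a self-adjoint Dirac operator, and
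$$\mathcal D_A^2=(\nabla^A)^*\nabla^A+\mathcal W_A,\qquad \mathcal W_A=\sum_{j<k}e_je_k\,\Omega^A(e_j,e_k),$$
where $\Omega^A$ is the curvature of $\nabla^A$.

For $A=0$ we have $\mathcal D_0(x+V)=-\operatorname{div}V+\nabla x+\operatorname{curl}V$. Its square is the Hodge Laplacian. Thus $\mathcal W_0=0\oplus\operatorname{Ric}$ and $\ker\mathcal D_0=\mathbb R\cdot1$.

The next estimate is in the spirit of the twisted Weitzenböck estimates of [GS].

**Lemma 3.1.** *For $0<s<1$, the endomorphism $\mathcal W_{-2sP}$ is positive definite. Moreover $\langle\mathcal W_{-P}v,v\rangle=(\kappa+\frac w2)|v|^2$ for $v\in\xi$.*

*Proof.* The endomorphism $\mathcal W_{-2sP}$ is a quadratic polynomial in $s$, and we know its value at $s=0$. At $s=1$ we have $\nabla^{-2P}\Phi=\nabla(\Phi R)R^{-1}$, so $\mathcal W_{-2P}$ is conjugate to $\mathcal W_0$ by right multiplication by $R$. The part of $\Omega^A(e_j,e_k)\Phi$ that is quadratic in $A$ is $-2\Phi\,(Ae_j\times Ae_k)$. By Lemma 2.1, the coefficient of $s^2$ is therefore $\Phi\mapsto-2wR\Phi R$.

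Write $\Phi=x+yR+v$ with $v\in\xi$, and put $v'=v\times R$. Then $\Phi R=-y+xR+v'$ and $-\langle R\Phi R,\Phi\rangle=x^2+y^2-|v|^2$. Regarding $\operatorname{Ric}$ as a quadratic form, we obtain
$$\begin{aligned}\langle\mathcal W_{-2sP}\Phi,\Phi\rangle
&=(1-s)\operatorname{Ric}(yR+v)+s\operatorname{Ric}(xR+v')-2s(1-s)w\,(x^2+y^2-|v|^2)\\
&=2w\Big((1-s)y+\frac{\langle Y,v\rangle}{2w}\Big)^2+2w\Big(sx+\frac{\langle Y,v'\rangle}{2w}\Big)^2+2s(1-s)w|v|^2\\
&\quad+\Big[(1-s)\operatorname{Ric}(v)+s\operatorname{Ric}(v')-\frac{|Y|^2|v|^2}{2w}\Big].\end{aligned}$$
The bracket is nonnegative by (H), and the other three terms form a positive definite form. The last assertion is the first line with $s=\frac12$ and $x=y=0$. ∎

Right multiplication by $R$ is parallel for $\nabla^{-P}$, because $\nabla_vR=R\,Pv-Pv\,R$. We use it as a complex structure on $\mathbb H$, writing $i\Phi=\Phi R$.

For a global oriented orthonormal frame $\mathbf e$, define $\Gamma\in\Gamma(\operatorname{End}TM)$ by $\nabla_ve_j=\Gamma(v)e_j-e_j\Gamma(v)$. In this frame $\nabla^\Gamma=d+\Gamma$, with $\Gamma$ acting on the left. This is the spin connection, so $\mathcal W_\Gamma=\operatorname{scal}/4$.

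Since $\xi$ is a trivial bundle, there is such a frame with $e_3=R$. For it, $\Gamma=-P+\beta\otimes R$ for a real 1-form $\beta$. That is,
$$\nabla^\Gamma=\nabla^{-P}+i\beta. \tag{3.1}$$
Along the segment between these two connections, the Weitzenböck term is an affine function of the parameter. It is positive at both ends, hence positive throughout.

**Proposition 3.2.** *The plane field $\xi$ is homotopic to $\xi_{\rm std}$.*

*Proof.* For any psc metric on $M$ and any oriented orthonormal frame, let $n(g,\mathbf e)$ be the spectral flow from $\mathcal D_\Gamma$ to $\mathcal D_0+\epsilon$, for small $\epsilon>0$. The operator $\mathcal D_\Gamma$ is invertible and $\ker\mathcal D_0$ always has dimension one. So $n$ is constant along paths of psc metrics and frames.

Two frames for the same metric are related by $e_j'=ue_ju^{-1}$ for a map $u:M\to Sp(1)$. Right multiplication by $u$ conjugates their operators $\mathcal D_\Gamma$. After complexification, this is an $SU(2)$ gauge transformation of the spin Dirac operator twisted by $\mathbb C^2$. By the index theorem on $S^1\times M$ [APS], the two values of $n$ differ by $\pm\deg u$. Thus frames with equal $n$ are homotopic.

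Now take our metric and a frame with $e_3=R$. Join $\Gamma$ to $-P$ linearly, and continue through $-2sP$ as $s$ decreases from $\frac12$ to a small positive number. By the discussion of (3.1) and by Lemma 3.1, all these operators are invertible. Since $P$ is symmetric with trace one,
$$\mathcal D_{-2sP}\,1=-2s\sum_je_j\,Pe_j=2s .$$
On the final segment, from $\mathcal D_{-2sP}$ to $\mathcal D_0+\epsilon$, there is exactly one eigenvalue near zero. Its eigenvector is $1$, and it stays positive. Hence $n(g,\mathbf e)=0$.

The same computation applies to a round metric with a positive Hopf field, which satisfies (H). By (F1), $g$ is joined to a round metric through psc metrics. Therefore $R$ is homotopic to a positive Hopf field. ∎

## 4. A closed four-manifold

**Assume from now on, for a contradiction, that $\xi$ is overtwisted.**

### 4.1. Topology

Choose a Legendrian unknot with $\mathrm{tb}=2$ in the complement of an overtwisted disc. For example, take the connected sum of the boundaries of three further disjoint overtwisted discs. Legendrian surgery on it is smooth $+1$ surgery, and produces an overtwisted $S^3$. By (F4), further Legendrian surgeries produce $(S^3,\xi_{\rm std})$. Cap this off with a rescaled symplectic K3 surface minus a Darboux ball.

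The result is a compact symplectic manifold $(Z,\omega)$ with concave boundary $(M,\xi)$. The closed manifold
$$X=B^4\cup_MZ$$
is simply connected, and $X=\mathbb{CP}^2\#X'$ with $b^+(X')\ge3$. By (F5),
$$\text{all Seiberg–Witten invariants of $X$ vanish.} \tag{4.1}$$

Let $\mathfrak s$ be the canonical spin$^c$ structure of $Z$, extended over the ball. By Proposition 3.2, an $\omega$-compatible almost complex structure extends over the ball. So $\mathfrak s$ comes from an almost complex structure on $X$, and its moduli space has expected dimension zero.

Attach the negative half of the symplectization to $Z$. After moving $\partial Z$ down this end, we obtain $\hat Z=((-\infty,0]\times M)\cup Z$ with
$$\omega=\tfrac r2\,d(e^{2t}\alpha)=re^{2t}(dt\wedge\alpha+*_M\alpha)$$
on the end. The constant $r>0$ is arbitrary, since we may rescale $\omega$. Fix a metric on $\hat Z$, independent of $r$, that equals $dt^2+g$ on the end and makes $\omega$ self-dual.

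### 4.2. Conventions

Write $F^+=F+*F$, and give $\Lambda^+$ half its usual inner product. Then $F\wedge\eta=\langle F^+,\eta\rangle\,\mathrm{vol}$ for $\eta\in\Lambda^+$. On $\mathbb R\times M$ we identify $v\in TM$ isometrically with $dt\wedge v+*_Mv\in\Lambda^+$. For $F=dt\wedge E+*_MB$ we then have
$$F^+=E+B,\qquad F\wedge F=2\langle E,B\rangle\,\mathrm{vol}.$$

On complex bundles, $\langle\,,\rangle$ denotes the real part of the Hermitian product. Unmarked norms $\|\cdot\|$ are $L^2$ norms. For $\psi\in S^+$ define $\sigma(\psi)\in\Lambda^+$ by
$$\langle F^+,\sigma(\psi)\rangle=-\langle i\operatorname{cl}(F)\psi,\psi\rangle,$$
where $\operatorname{cl}$ is Clifford multiplication.

Let $\nabla$ be a spin$^c$ connection, and write $D^*D=\nabla^*\nabla+\mathcal W$ for its Dirac operator. For a real 1-form $m$, let $\nabla^m=\nabla+im$, with Dirac operator $D_m$. For compactly supported $\psi$, the Weitzenböck formula reads
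$$\|D_m\psi\|^2=q_m(\psi)-\int\langle(dm)^+,\sigma(\psi)\rangle,\qquad q_m(\psi):=\int|\nabla^m\psi|^2+\langle\mathcal W\psi,\psi\rangle. \tag{4.2}$$

On $\mathbb R\times M$ we use the model $S^\pm=\mathbb H$. As maps $S^+\to S^-$, we let $\operatorname{cl}(dt)$ be the identity and $\operatorname{cl}(v)$ be left multiplication by $-v$. Then $\operatorname{cl}(F)$ acts on $S^+$ as left multiplication by $E+B$, and
$$\sigma(\Phi)=\Phi R\bar\Phi .$$
In particular $|\sigma(\psi)|=|\psi|^2$.

### 4.3. The canonical spinor

The form $\omega$ determines, up to isomorphism, the canonical spin$^c$ structure on $\hat Z$ together with a spinor $\Psi$ such that $\sigma(\Psi)=\omega$. Write $\Psi=\rho\psi_0$ with $\rho>0$ and $|\psi_0|=1$. Let $\nabla$ be the unique spin$^c$ connection with $\langle\nabla\psi_0,i\psi_0\rangle=0$.

As in [Ta, KM1], we have $D\Psi=0$. Indeed, $d^*\omega=0$ gives
$$\langle i\operatorname{cl}(v)D\Psi,\Psi\rangle=-\langle i\nabla_v\Psi,\Psi\rangle-\tfrac12\sum_a(\nabla_a\omega)(v,e_a)=0$$
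for every $v$, and the spinors $i\operatorname{cl}(v)\Psi$ span $S^-$ over $\mathbb R$.

On the end, $\rho^2=re^{2t}$ and $\psi_0=1$, and the Hermitian complement of $\psi_0$ is $\xi$. The connection $\nabla$ is the pullback of $\nabla^{-P}$, because $\nabla^{-P}_v1=-Pv\in\xi$. Thus $D=\partial_t-\mathcal D_{-P}$ and $\mathcal W=\mathcal W_{-P}>0$ on the end.

### 4.4. Filling in the ball

By (F1) and (F2), $g$ extends to a psc metric on $B^4$ with an arbitrarily long product collar. Use the spin connection inside the ball, and interpolate along the collar to $\nabla^{-P}$ by means of (3.1). If the interpolation is slow enough, $\mathcal W$ stays positive. Fix such a ball and connection, and for large $T$ put
$$X_T=B^4\cup([-2T,0]\times M)\cup Z\cong X .$$
We call $[-2T,0]\times M$ the neck. On the ball and the neck, $\mathcal W$ has a positive lower bound independent of $T$. The Sobolev embedding $H^1\subset L^4$ on $X_T$ is also uniform in $T$.

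## 5. The main inequality

Put $Z_1=([-1,0]\times M)\cup Z$. Fix a smooth function $\nu(t)\in[0,1]$ that equals $1$ for $t\le-1$ and $0$ near $t=0$. Extend it by zero over $Z$.

Write spinors on $\hat Z$ as
$$\psi=\rho(f\psi_0+h),$$
where $f$ is a complex function and $h$ is a section of $\psi_0^\perp$. Put $\nabla^mf=df+imf$, and let $\nabla^mh$ denote the projection of the covariant derivative to $\psi_0^\perp$. On the end, write $dm=dt\wedge E+*_MB$.

**Proposition 5.1.** *If $r$ is large enough, there is $c>0$ such that, for every real 1-form $m$ and every compactly supported $\psi$ on $\hat Z$,*
$$q_m(\psi)-\int\nu\langle PE,\sigma(\psi)\rangle+\frac14\int_{Z_1}|\sigma(\psi)-\omega|^2\ \ge\ c\int\rho^2\big(|\nabla^mf|^2+|\nabla^mh|^2+|h|^2\big).$$

*Proof.* **Step 1: expansion around $\Psi$.** Put
$$Lf=-\sum_a(\nabla^m_af)\,\nabla_a\psi_0\in\psi_0^\perp .$$
Since $(\nabla^*\nabla+\mathcal W)\Psi=0$, we have
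$$\big((\nabla^m)^*\nabla^m+\mathcal W\big)(f\Psi)=\rho^{-1}(\nabla^m)^*(\rho^2\nabla^mf)\,\psi_0+2\rho Lf .$$
The $\psi_0$-component of the covariant derivative of the spinor $\rho h$ has norm $\rho|\nabla\psi_0||h|$. Integration by parts therefore gives
$$q_m(\psi)=\int\rho^2\Big(|\nabla^mf|^2+|\nabla^mh|^2+V|h|^2+4\langle Lf,h\rangle\Big), \tag{5.1}$$
where
$$V|h|^2=\langle\mathcal Wh,h\rangle+\big(|\nabla\psi_0|^2-\rho^{-1}\operatorname{div}\nabla\rho\big)|h|^2 .$$
Neither $V$ nor $L$ depends on $r$. On the end, Lemmas 2.1 and 3.1 give
$$Lf=\sum_{j=1}^3(\nabla^m_jf)\,Pe_j,\qquad V=\big(\kappa+\tfrac w2\big)+\big(1-\tfrac w2\big)-1=\kappa .$$

**Step 2: rewriting the cross term.** Let $L^*$ be the formal adjoint of $L$ on the slices $\{t\}\times M$. Commuting derivatives gives
$$\nabla^m_tLf=L\nabla^m_tf+if\,PE .$$
Left multiplication by $PE\in\xi$ exchanges $\mathbb C\psi_0$ and $\xi$, so
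$$\langle PE,\sigma(\psi)\rangle=-2\rho^2\langle if\,PE,h\rangle .$$
Subtract $0=\int\partial_t\big(2\nu\rho^2\langle Lf,h\rangle\big)$ from (5.1), and use $\partial_t\rho^2=2\rho^2$. This gives
$$q_m(\psi)-\int\nu\langle PE,\sigma(\psi)\rangle=\int\rho^2\mathcal Q,$$
where
$$\begin{aligned}\mathcal Q={}&|\nabla^mf|^2+|\nabla^mh|^2+V|h|^2-2\nu\langle\nabla^m_tf,L^*h\rangle-2\nu\langle Lf,\nabla^m_th\rangle\\&+(4-4\nu-2\nu')\langle Lf,h\rangle .\end{aligned} \tag{5.2}$$

**Step 3: positivity for $t\le-1$.** Here $\nu=1$ and the last term of (5.2) vanishes. Let $\nabla^m_M$ denote the derivative along $M$. Since $|\operatorname{div}P|=\frac12|Y|$,
$$|Lf|\le|P|\,|\nabla^m_Mf|,\qquad |L^*h|\le|P|\,|\nabla^m_Mh|+\tfrac12|Y||h| . \tag{5.3}$$
By (H),
$$\vartheta^2:=\max_M\Big(|P|^2+\frac{|Y|^2}{4\kappa}\Big)=\max_M\Big(1-\frac{2w\kappa-|Y|^2}{4\kappa}\Big)<1 .$$
Hence $|Lf|\le\vartheta|\nabla^m_Mf|$ and $|L^*h|\le\vartheta(|\nabla^m_Mh|^2+\kappa|h|^2)^{1/2}$. It follows that
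$$\mathcal Q\ge(1-\vartheta)\big(|\nabla^mf|^2+|\nabla^mh|^2+\kappa|h|^2\big).$$

**Step 4: the compact part.** On $Z_1$, the cross terms of (5.2) that contain two derivatives are still controlled by (5.3). Every other cross term contains an undifferentiated $h$. So there are $c,C_0>0$, independent of $r$ and $m$, such that on $Z_1$
$$\mathcal Q\ge c\big(|\nabla^mf|^2+|\nabla^mh|^2+|h|^2\big)-C_0|h|^2 .$$
From $\langle\sigma(\psi),\omega\rangle=\rho^4(|f|^2-|h|^2)$ we get
$$|\sigma(\psi)-\omega|^2=(|\psi|^2-\rho^2)^2+4\rho^4|h|^2. \tag{5.4}$$
Choose $r$ so that $\rho^2\ge C_0$ on $Z_1$. Then $\frac14|\sigma(\psi)-\omega|^2\ge C_0\rho^2|h|^2$ there, which completes the proof. ∎

We fix such an $r$. In the next section, constants are independent of $T$ until $T$ is fixed.

## 6. Counting monopoles

### 6.1. The deformed equations

Choose smooth functions $\chi,\tilde\chi$ on $X_T$ with $\chi^2+\tilde\chi^2=1$ and $|d\chi|+|d\tilde\chi|\le C/T$. We require $\chi=0$ on a neighbourhood of the ball, and $\chi=1$ for $t\ge-T$ and on $Z$. Put
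$$\Psi_T=\chi\Psi,\qquad \omega_T=\sigma(\Psi_T)=\chi^2\omega .$$

For $s\in[0,1]$ let $G_s=1-s\nu\chi^2P$. By Lemma 2.1, $\gamma_0\le G_s\le1$ for a constant $\gamma_0>0$. Define a bundle map $\Pi_s:\Lambda^2\to\Lambda^+$ by
$$\Pi_sF=G_sE+B\ \text{ on the neck},\qquad \Pi_sF=F^+\ \text{ elsewhere}.$$
For $\eta\in\Omega^+(X_T)$ consider the equations
$$D_m\psi=0,\qquad \Pi_sdm+\sigma(\psi)=\eta,\qquad d^*m=0. \tag{6.1}$$
Since $b_1(X)=0$, the remaining gauge group is the circle of constants. For $s=0$ these are the usual perturbed Seiberg–Witten equations, up to normalization.

We will count solutions for $s=1$ and $\eta=\omega_T$. These are the zeros, with $d^*m=0$, of the map $\mathcal F:H^1\to L^2$ given by
$$\mathcal F(m,\psi)=\big(D_m\psi,\ \Pi_1dm+\sigma(\psi)-\omega_T\big).$$

In pointwise computations away from the neck, we decompose $F$ into $E$ and $B$ using any oriented orthonormal frame, and set $G_s=1$. All integral estimates below extend from smooth to $H^1$ configurations by density.

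**Lemma 6.1.** *If $d^*m=0$, then $\|m\|_{H^1}\le C\|\Pi_sdm\|$.*

*Proof.* The form $|G_sE+B|^2-2\gamma_0\langle E,B\rangle$ is uniformly positive definite. Indeed, in an eigendirection of $G_s$ with eigenvalue $\gamma$ it is $\gamma^2E^2+B^2+2(\gamma-\gamma_0)EB$. Since $\int dm\wedge dm=0$, it follows that $\|dm\|\le C\|\Pi_sdm\|$.

Next we construct a primitive of $dm$ with $L^2$ norm at most $C\|dm\|$. On the neck, subtract an exact form from $m$ to obtain $a_0\,dt+a$, where on each slice $a$ is coclosed and $a_0$ has mean zero. Since $b_1(M)=0$, we have $\|a\|\le C\|B\|$. The decomposition $E=\partial_ta-d_Ma_0$ is orthogonal, so $\|a_0\|\le C\|E\|$.

On $Z_1$, and on the ball together with a unit length of neck, Hodge theory on a fixed compact manifold gives primitives with the same bound. On the two overlaps, the primitives differ by differentials of functions of $H^1$ norm at most $C\|dm\|$. Patching with cutoffs gives the required global primitive.

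Since $b_1(X)=0$, the coclosed primitive has the least norm. So $\|m\|\le C\|dm\|$. Bochner's formula then bounds $\|\nabla m\|$. ∎

The pointwise inequality also shows that $d^*\oplus\Pi_sd$ is elliptic, because decomposable 2-forms have $\langle E,B\rangle=0$. Its index is therefore independent of $s$.

### 6.2. An a priori estimate

**Proposition 6.2.** *For large $T$, if $d^*m=0$ and $\|\mathcal F(m,\psi)\|\le1$, then*
$$\|m\|_{H^1}+\min_{|z|=1}\|\psi-z\Psi_T\|_{H^1}\le C\big(\|\mathcal F(m,\psi)\|+e^{-T}\big).$$

*Proof.* Put $\varepsilon=\|\mathcal F\|+e^{-T}$. On the neck $\omega_T$ is a multiple of $R$, so $\langle PE,\omega_T\rangle=0$. By (4.2),
$$\begin{aligned}\|\mathcal F\|^2&\ge\|D_m\psi\|^2+\tfrac12\|\Pi_1dm+\sigma(\psi)-\omega_T\|^2\\
&=q_m(\psi)-\int\nu\langle PE,\sigma(\chi\psi)\rangle-\int dm\wedge\omega_T+\tfrac12\|\Pi_1dm\|^2+\tfrac12\|\sigma(\psi)-\omega_T\|^2 .\end{aligned}$$
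We also have the localization formula
$$q_m(\psi)=q_m(\chi\psi)+q_m(\tilde\chi\psi)-\int\big(|d\chi|^2+|d\tilde\chi|^2\big)|\psi|^2 .$$

Regard $\chi\psi=\rho(f\psi_0+h)$ as a compactly supported spinor on $\hat Z$, and define $N\ge0$ by
$$\begin{aligned}N^2={}&\|m\|_{H^1}^2+\|\sigma(\psi)-\omega_T\|^2+\|\tilde\chi\psi\|^2+\|\nabla^m(\tilde\chi\psi)\|^2\\&+\int\rho^2\big(|\nabla^mf|^2+|\nabla^mh|^2+|h|^2\big).\end{aligned}$$
Apply Proposition 5.1 to $\chi\psi$, the positivity of $\mathcal W$ to $\tilde\chi\psi$, and Lemma 6.1 to $m$. We obtain
$$cN^2\le\|\mathcal F\|^2+\Big|\int m\wedge d\omega_T\Big|+\frac C{T^2}\int_{[-2T,-T]\times M}|\psi|^2. \tag{6.2}$$
The middle term is at most $Ce^{-T}N$, because $d\omega_T=d(\chi^2)\wedge\omega$ is supported where $t\le-T$.

For the last term we use a weighted Poincaré inequality. If $u$ is a compactly supported function on $\hat Z$, with mean $u_0$ over $Z_1$, then
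$$\int\rho^2|u-u_0|^2\le C\int\rho^2|du|^2. \tag{6.3}$$
This follows from the Poincaré and trace inequalities on $Z_1$, together with
$$\int_{-\infty}^0e^{2t}|v|^2\,dt\le|v(0)|^2+\int_{-\infty}^0e^{2t}|v'|^2\,dt .$$

Apply (6.3) to $u=|f|$, using Kato's inequality $|d|f||\le|\nabla^mf|$. Here $u_0^2\le C(1+N)$ by (5.4). Since $|\psi|^2=|\tilde\chi\psi|^2+\rho^2|h|^2+\rho^2|f|^2$, we get
$$\int_{[-2T,-T]\times M}|\psi|^2\le CN^2+Ce^{-2T}(1+N).$$
For large $T$, (6.2) now gives $N\le C\varepsilon$.

In particular $N$ is bounded. By Kato's inequality and (6.3), the functions $\rho|f|$, $\rho|h|$ and $|\tilde\chi\psi|$ are bounded in $H^1$, hence in $L^4$. Since $\|m\|_{L^4}\le C\varepsilon$, we may replace $\nabla^m$ by $\nabla$ in the estimate for $N$:
$$\|\rho\,df\|+\|\rho h\|_{H^1}+\|\tilde\chi\psi\|_{H^1}\le C\varepsilon .$$
Let $z$ be the mean of $f$ over $Z_1$. Then
$$\psi-z\Psi_T=\chi(f-z)\Psi+\chi\rho h+\tilde\chi^2\psi,$$
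and (6.3) gives $\|\psi-z\Psi_T\|_{H^1}\le C\varepsilon$. Finally, (5.4) gives $\||\psi|-\rho\|_{L^2(Z_1)}\le C\varepsilon$. Thus $\big||z|-1\big|\le C\varepsilon$, and we may replace $z$ by a unit complex number. ∎

**Proposition 6.3.** *For large $T$, equations (6.1) with $s=1$ and $\eta=\omega_T$ have exactly one $H^1$ solution up to gauge. It is irreducible and regular.*

*Proof.* Let $\mathcal S$ be the space of $H^1$ pairs $x=(m,\varphi)$ with $d^*m=0$ and $\langle\varphi,i\Psi_T\rangle_{H^1}=0$. On $\mathcal S$ expand
$$\mathcal F(m,\Psi_T+\varphi)=\mathcal F_0+\mathcal Lx+\mathcal B(x,x).$$
Here $\|\mathcal F_0\|=\|\operatorname{cl}(d\chi)\Psi\|\le Ce^{-T}$. The linear map $\mathcal L$ and the bilinear map $\mathcal B$ are bounded from $H^1$ to $L^2$, uniformly in $T$.

For small $x\in\mathcal S$, the point of the circle $\{z\Psi_T:|z|=1\}$ closest to $\Psi_T+\varphi$ is $\Psi_T$. So if $\|x\|_{H^1}=\delta$ is small, Proposition 6.2 gives
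$$\delta\le C\big(\|\mathcal Lx\|+\delta^2+e^{-T}\big).$$
Fix $\delta$ small, and then take $T$ large. By linearity, $\|x\|_{H^1}\le 2C\|\mathcal Lx\|$ for all $x\in\mathcal S$.

The operator $\mathcal L$ is Fredholm. Its index is $2\operatorname{ind}_{\mathbb C}D-1-b^+(X)$, the expected dimension for $\mathfrak s$, which is zero by §4.1. So $\mathcal L$ is invertible, with a uniformly bounded inverse.

The contraction principle now gives exactly one zero in a ball of $\mathcal S$ whose radius is small but independent of $T$. At that zero the derivative is invertible and $\psi\not\equiv0$. By Proposition 6.2, every solution can be rotated by a constant phase so that it corresponds to some $x\in\mathcal S$ with $\|x\|_{H^1}\le Ce^{-T}$. For large $T$ this lies in the ball. ∎

### 6.3. Deformation to the usual equations

Fix a large $T$. To prove compactness for (6.1) we use convergence of energy, as in [KM2, §5].

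**Lemma 6.4.** *Let $s_n\to s$ and $\eta_n\to\eta$ in $C^\infty$, and let $(m_n,\psi_n)$ be corresponding $H^1$ solutions of (6.1). Then these solutions are smooth, and a subsequence converges in $C^\infty$.*

*Proof.* Substitute $\sigma(\psi)=\eta-\Pi_sdm$ in (4.2), and use $\int\langle E,B\rangle=0$. Every solution satisfies
$$\|\nabla^m\psi\|^2+\int\Big(\langle G_sE,E\rangle+\langle G_sE,B\rangle+|B|^2\Big)=\int dm\wedge\eta-\int\langle\mathcal W\psi,\psi\rangle. \tag{6.4}$$
The quadratic form in $(E,B)$ is uniformly positive definite, since $\gamma_0\le G_s\le1$. Also $|\psi|^2=|\eta-\Pi_sdm|$, so the right side is at most $C(1+\|dm\|)$. This bounds $dm_n$ and $\nabla^{m_n}\psi_n$ in $L^2$, and $\psi_n$ in $L^4$. Hence $(m_n,\psi_n)$ is bounded in $H^1$.

A subsequence converges weakly in $H^1$ to a solution $(m,\psi)$, which also satisfies (6.4). The right sides of (6.4) converge, so the left sides converge. Weak convergence together with convergence of norms gives $dm_n\to dm$ strongly in $L^2$. Thus $m_n\to m$ in $H^1$, and so in $L^4$.

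For large $n$, write $m_n=m'+m_n''$, with one fixed smooth $m'$ and with $\|m_n''\|_{L^4}$ as small as we wish. Let $\mathbf D$ be the self-adjoint background Dirac operator on $S^+\oplus S^-$. Then $\mathbf D+i+i\operatorname{cl}(m_n'')$ is uniformly invertible from $W^{1,p}$ to $L^p$ for $p=2$ and $p=3$. It sends $\psi_n$ to $i\psi_n-i\operatorname{cl}(m')\psi_n$, which is bounded in $L^3$.

Therefore $\psi_n$ is bounded in $W^{1,3}\subset L^{12}$. Ellipticity of $d^*\oplus\Pi_{s_n}d$ then bounds $m_n$ in $W^{1,6}\subset L^\infty$. Standard bootstrapping bounds all derivatives. The same argument, applied to a single solution, shows that it is smooth. ∎

**Proof of Theorem B.** Join $(s,\eta)=(1,\omega_T)$ to $(0,\eta_0)$, with $\eta_0$ generic, by a generic path $(s,\eta_s)$.

Reducible solutions occur only when $\eta_s$ lies in the image of $\Pi_sd$. By Lemma 6.1 and constancy of the index, this image has codimension $b^+(X)\ge4$. So the path avoids reducibles.

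At irreducible solutions the usual transversality argument [Mo] applies unchanged. Variations of $\eta$ span the target of the curvature equation. Variations of $m$ and $\psi$ span the target of the Dirac equation, by unique continuation.

By Lemma 6.4, the parametrized moduli space is therefore a compact 1-manifold. By Proposition 6.3, it has exactly one boundary point over $s=1$. Hence $SW(X,\mathfrak s)$ is odd, which contradicts (4.1). So $\xi$ is tight, and it is standard by (F3). ∎

Together with Proposition 2.2, this also proves Theorem A.

## 7. Sharpness: proof of Proposition C

We use torus-invariant contact forms, as in the Lutz twist.

**The ansatz.** Let $a(x)>0$ and $\tau(x)\in[0,1]$ be functions on an interval $I$, and put $u=a'/a$. Let $\beta(x),\alpha(x)$ be a basis of $(\mathbb R^2)^*$ solving
$$\alpha'=2\beta,\qquad \beta'=u\beta-2\tau\alpha .$$
On $I\times\mathbb R^2$, the metric $dx^2+\beta^2+\alpha^2$ is compatible with $\alpha$, with $\theta=2$.

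By Koszul's formula, the dual frame is a frame as in §2, with $\varpi_1=0$, $\varpi_2=u$ and $\varpi_3=1-\tau$. The computations of §2 show that the only possibly nonzero entries of $\mathcal E$ are
$$\mathcal E_{11}=(1-\tau)^2,\qquad \mathcal E_{22}=(1-\tau)(1+3\tau),$$
$$\mathcal E_{33}=-\frac{a''}a-(1-\tau)(3+\tau),\qquad \mathcal E_{23}=\mathcal E_{32}=\pm(\tau'+2\tau u).$$

**Curvature.** Let $0<\epsilon\le1$. Start with $a=\sin^\gamma x$ on $(0,\pi)$, where $\gamma>0$ is small. Then $u=\gamma\cot x$ and
$$-a''/a=\gamma+(\gamma^{-1}-1)u^2\ge12u^2/\epsilon .$$
Choose $\tau=1$ where $|u|\le1$, and $\tau=0$ near the endpoints, with $|\tau'|\le|u|$. This is possible because $\int|u|$ diverges at both endpoints. Then $\mathcal E_{33}\ge9u^2/\epsilon$ and $|\mathcal E_{23}|\le3|u|$. Hence $\mathcal E\ge-\epsilon$, that is, $\sec\ge-\epsilon$.

In each end region where $\tau=0$, continue $a$ instead as a solution of $a''=-Qa$, with $Q\ge3$, until it vanishes. Take $Q$ constant near that zero. In these regions $\mathcal E=\operatorname{diag}(1,1,Q-3)\ge0$. By concavity and $|u|\ge1$, the new interval $(x_0,x_1)$ has length at most $\pi+2$.

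**Closing up.** Near $x_0$, write $Q=k^2$ and $\varrho=x-x_0$. In suitable linear coordinates $(\phi,z)$ on $\mathbb R^2$,
$$\beta=k^{-1}\sin(k\varrho)\,d\phi,\qquad \alpha=dz+2k^{-2}(1-\cos k\varrho)\,d\phi .$$
The metric and the contact form extend smoothly over $\varrho=0$ after we divide by $v_0=2\pi\partial_\phi$. Define $v_1$ at $x_1$ in the same way.

The function $y=\alpha(v_0)$ satisfies
$$(y'/a)'+4\tau y/a=0,$$
and $v_0,v_1$ are independent exactly when $y(x_1)\ne0$. If $y(x_1)=0$, lower $\tau$ slightly to $\tilde\tau$ on a short interval where $\tau=1$ and $y\neq0$. The new solution $\tilde y$ cannot vanish at $x_1$, since the Wronskian identity would then give $\int(\tau-\tilde\tau)y\tilde y/a=0$. A small enough change keeps $\sec\ge-2\epsilon$.

Divide $\mathbb R^2$ by the lattice $\mathbb Zv_0+\mathbb Zv_1$, and collapse the $v_j$-circles at $x_j$. The result is $S^3$ with a contact form and a compatible metric.

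**Overtwistedness.** As $\gamma\to0$, the equation for $y$ tends to $y''+4y=0$ on $[\pi/8,7\pi/8]$. This interval is longer than $\pi/2$, so for small $\gamma$ the function $y$ has a zero $x_*$ in it. A meridian disc of the solid torus $\{x\le x_*\}$ is then tangent to $\xi$ along its boundary. So $\xi$ is overtwisted.

**Diameter.** On $(x_0,\pi/2]$ we have $u\ge0$, and the equations for $\alpha,\beta$ give $(\log|v_0|)'\le1+u$. Also $|v_0|/a\to2\pi/a'(x_0)$ as $x\to x_0$. Concavity gives $a(\pi/2)\le(\pi+2)\,a'(x_0)$. Thus $|v_0|$ is bounded at $x=\pi/2$ by a universal constant, and the same holds for $|v_1|$.

The middle torus therefore has bounded diameter, and every point lies within distance $\pi+2$ of it. Since $\epsilon$ was arbitrary, Proposition C follows. ∎
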